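\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[boxruled,noend]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{oq}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\Omegaish}{\widetilde{\Omega}}
\renewcommand{\arraystretch}{1.35}

\title{Count Your Losses: Free edge fault tolerance\\ for distance oracles of optimal stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(2k-1)$-distance oracle is a bit string from which the distances of an $n$-node graph can be read up to a factor of $2k-1$. About $n^{1+1/k}$ bits suffice, and this is optimal under the girth conjecture. To survive $f$ edge failures one can store a fault tolerant spanner, which is larger by a factor polynomial in $f$. Bodwin, Dinitz, and Nazari [ITCS 2023] removed this factor for odd $k$, using emulators whose weights are recomputed from the input graph after every failure.

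We show that no access to the input graph is needed, and that the parity of $k$ plays no role. For every $k\ge 2$ we construct a deterministic $(2k-1)$-distance oracle on $\Oish(n^{1+1/k})$ bits that is correct under \emph{every} set of at most $n^{1/(2k)}$ failed edges. For example, stretch $3$ under $n^{1/4}$ faults takes $\Oish(n^{3/2})$ bits, while spanners and emulators both need $\Omega(n^{13/8})$ edges. Together with a lower bound of Parter and Tzalik, this shows that the number of faults a deterministic oracle can tolerate for free is $n^{\Theta(1/k)}$. For randomized oracles and oblivious faults, we prove that this number lies between $n^{1/k}$ and $n^{O((\log k)/k)}$.
\end{abstract}

\section{Introduction}

How much of a graph must we remember in order to estimate its distances? One can keep a sparse subgraph (a \emph{spanner}), a sparse weighted graph on the same nodes (an \emph{emulator}), or an arbitrary data structure. This paper is about the last option.

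\begin{definition}[Distance Oracles]
A $t$-distance oracle for a graph $G$ is a bit string from which a fixed query algorithm, given nodes $u,v$ and no access to $G$, computes a value between $\dist_G(u,v)$ and $t\cdot\dist_G(u,v)$. We call $t$ the stretch.
\end{definition}

When nothing fails, the three options have essentially the same size.

\begin{theorem}[\cite{ADDJS93,TZ05}]\label{thm:classic}
For each fixed $k$, every $n$-node graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, and hence a $(2k-1)$-distance oracle on $O(n^{1+1/k})$ words. If the girth conjecture \cite{Erdos64} holds, then oracles of this stretch need $\Omega(n^{1+1/k})$ bits, even for unweighted graphs.
\end{theorem}

\subsection{Fault-Tolerance}

Now suppose that a set $F$ of at most $f$ edges fails after the structure has been built, and that we want the distances of $G\setminus F$. The \emph{price of fault tolerance} is the factor by which the size must exceed $n^{1+1/k}$. For spanners, a long sequence of papers \cite{CLPR10,BDPW18,BP19,BDR22} has shown that the price is polynomial in $f$.

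Bodwin, Dinitz, and Nazari \cite{BDN23} found a setting in which the price disappears. For odd $k$, their emulators have $O(n^{1+1/k})$ edges and tolerate polynomially many faults. In their model, the weight of each emulator edge $(u,v)$ is reset to $\dist_{G\setminus F}(u,v)$ after the failures. This describes overlay networks well, but it means that the emulator does not compress $G$: the new weights come from the whole input graph. It therefore remained possible that any self-contained structure of stretch $2k-1$ must pay a polynomial price. We show that it need not.

\subsubsection{Fault-Tolerance Definitions and Previous Results}

Our graphs are simple and undirected, with integer weights in $[W]=\{1,\dots,W\}$. We write an edge as a triple $(u,v,w)$, in which the order of $u$ and $v$ does not matter. Thus, as in \cite{PT26}, a failed edge is reported together with its weight. A word has $O(\log(nW))$ bits, and $\Oish$ and $\Omegaish$ hide powers of $\log(nW)$.

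\begin{definition}[EFT Distance Oracles]\label{def:eft}
A \emph{valid query} for $G=(V,E)$ consists of two nodes $u,v$ and a set $F\subseteq E$ with $|F|\le f$. An answer $\widehat d$ is correct if
\[\dist_{G\setminus F}(u,v)\le \widehat d\le t\cdot\dist_{G\setminus F}(u,v).\]
A \emph{deterministic} $f$-edge fault tolerant (EFT) $t$-distance oracle is a bit string from which a fixed algorithm answers all valid queries correctly. An \emph{oblivious} one is a random bit string from which each fixed valid query is answered correctly with probability at least $2/3$.
\end{definition}

An EFT spanner is a subgraph $H$ for which $\dist_{H\setminus F}(u,v)$ is always a correct answer, so it is a deterministic oracle. For fixed $k$, Bodwin, Dinitz, and Robelle \cite{BDR22} construct such spanners with $O(f^{1/2-1/(2k)}n^{1+1/k}+fn)$ edges when $k$ is odd, and $O(f^{1/2}n^{1+1/k}+fn)$ edges when $k$ is even. Bodwin, Dinitz, Parter, and Vassilevska Williams \cite{BDPW18} proved that
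\begin{equation}\label{eq:spannerlb}
\Omega\left(f^{\frac12-\frac1{2k}}\,n^{1+\frac1k}\right)
\end{equation}
edges are needed under the girth conjecture. For stretch $3$ the tight bound is $\Theta(f^{1/2}n^{3/2})$, both for spanners \cite{BDPW18} and for emulators \cite{BDN23}.

The bound \eqref{eq:spannerlb} was also stated in \cite{BDPW18} for the number of bits in an arbitrary data structure. As Khanna, Konrad, and Putterman \cite{KKP26} explain, that proof needs queries in which $F$ contains pairs that are not edges of $G$. Under the promise $F\subseteq E$, they obtain deterministic oracles on $\Oish(n\sqrt f)$ bits with stretch $O(\log n\log\log n)$, and on $\Oish(n^{3/2}f^{1/3})$ bits with stretch $7$ when $n\le f\le n^{3/2}$. These results beat the $fn$ term in the size of spanners. They leave open whether \eqref{eq:spannerlb} holds for oracles. Parter and Tzalik \cite{PT26} prove that deterministic oracles need $\Omegaish(f^{1/4}n)$ bits even to decide connectivity, and they ask for the tradeoff between space and stretch.

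A separate line of work aims at fast queries. It either accepts a larger stretch \cite{CLPR12,HLRS26} or handles only $o(\log n/\log\log n)$ faults \cite{BCCFKS23}. To our knowledge, for fixed $k$ and $f\le n^{1/k}$, no oracle of stretch $2k-1$ was known to be polynomially smaller than an EFT spanner.

\subsection{Our Results}

We begin with stretch $3$, where even emulators pay a polynomial price.

\begin{theorem}[Main Result, $k=2$]\label{thm:two}
Every $n$-node graph has a deterministic $f$-EFT $3$-distance oracle on $\Oish(n^{3/2}+n^{4/3}f^{2/3})$ bits.
\end{theorem}

This bound does not depend on $f$ until $f=n^{1/4}$. It is polynomially below $f^{1/2}n^{3/2}$ whenever $n^{\varepsilon}\le f\le n^{1-\varepsilon}$. It is the first case of the following theorem.

\begin{theorem}[Main Result]\label{thm:main}
For all integers $2\le k\le\log_2 n$ and $f\ge1$, every graph with $n$ nodes and $m$ edges has a deterministic $f$-EFT $(2k-1)$-distance oracle on
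\[\Oish\left(n^{1+\frac1k}+n^{1+\frac1{2k-1}}f^{1-\frac1{2k-1}}\right)\]
bits. In particular, $\Oish(n^{1+1/k})$ bits suffice for $f\le n^{1/(2k)}$. A randomized algorithm outputs such an oracle with high probability in time $\Oish(m+n)$, and a query takes time $\Oish(n^2)$.
\end{theorem}

So the bound \eqref{eq:spannerlb} is false for oracles in the sense of Definition~\ref{def:eft}, for every fixed $k\ge2$. The stretch is exactly $2k-1$, also on weighted graphs. Randomness is used only to find the oracle, and for polynomial weights the result can be certified in polynomial time (Section~\ref{sec:certify}). On unweighted graphs, a slightly smaller $f$ removes the logarithmic overhead as well, and we recover the upper bound of Theorem~\ref{thm:classic} up to a constant.

\begin{theorem}\label{thm:exactfree}
Fix $k\ge2$ and $c<1/(2k)$. For $f\le n^c$, every unweighted $n$-node graph has a deterministic $f$-EFT $(2k-1)$-distance oracle on $O(n^{1+1/k})$ words.
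\end{theorem}

Against oblivious faults, the same structure has a larger free range and faster queries.

\begin{theorem}[Oblivious Faults]\label{thm:oblivious}
For $2\le k\le\log_2 n$ and $f\ge1$, every $n$-node graph has an oblivious $f$-EFT $(2k-1)$-distance oracle whose size and query time are $\Oish(n^{1+1/k}+fn)$.
\end{theorem}

The lower bound of \cite{PT26} limits how far Theorem~\ref{thm:main} can be extended. No argument about connectivity can do this for Theorem~\ref{thm:oblivious}, since oblivious connectivity oracles take $\Oish(n)$ bits for every $f$ \cite{DP20}. We prove a lower bound that uses distances. Related bounds were known for a restricted class of linear sketches \cite{CKL22}; ours is unconditional and applies to every oracle.

\begin{theorem}[Lower Bound]\label{thm:lower}
Let $k\ge2$, $\ell=\lceil\log_2(2k)\rceil$, and $256k^2\le f\le n^2$. Oblivious $f$-EFT $(2k-1)$-distance oracles for unweighted $n$-node graphs need $\Omega(nf^{1/(2\ell)}/k)$ bits in the worst case.
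\end{theorem}

For fixed $k$, define the \emph{free exponent} of a model to be the supremum of all $c\in[0,2]$ such that size $\Oish(n^{1+1/k})$ suffices for $n^c$ faults in unweighted graphs.

\begin{corollary}\label{cor:exponent}
For every $k\ge2$, the free exponent of deterministic oracles lies in $[\frac1{2k},\frac4k]$, and that of oblivious oracles lies in $[\frac1k,\frac{2\lceil\log_2(2k)\rceil}{k}]$.
\end{corollary}

\begin{table}[t]\centering
\begin{tabular}{l|c|c}
Structure of stretch $2k-1$ & Free exponent is at least & and at most\\ \hline
Spanners \cite{BDPW18} & $0$ & $0$ (girth conjecture)\\ \hline
Emulators \cite{BDN23}, $k=2$ & $0$ & $0$\\
Emulators \cite{BDN23}, $k=3$ & $2/9$ & $1/3$\\
Emulators \cite{BDN23}, odd $k\ge5$ & $2/(k(k+1))$ & $1/k$\\
Emulators \cite{BDN23}, even $k\ge4$ & $0$ & $1/k$\\ \hline
Deterministic oracles, all $k\ge2$ & $\boldsymbol{1/(2k)}$ & $4/k$ \cite{PT26}\\
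Oblivious oracles, all $k\ge2$ & $\boldsymbol{1/k}$ & $\boldsymbol{2\lceil\log_2(2k)\rceil/k}$
\end{tabular}
\caption{\label{tbl}Bounds on the range of free edge fault tolerance. Bold entries are proved here. Emulators receive new weights from $G\setminus F$, while oracles receive only $F$.}
\end{table}

The two open questions of \cite{BDN23} ask whether fault tolerance can be free for even $k$, and where between $\Omega(1/k^2)$ and $1/k$ the free exponent lies. For deterministic oracles, Corollary~\ref{cor:exponent} answers the corresponding questions: it is free for every $k$, and the exponent is $\Theta(1/k)$ (see Table~\ref{tbl}). Oracles and emulators are formally incomparable, and we prove no new bounds in the emulator model itself.

\subsection{Open Problems}

A constant factor remains in the deterministic exponent. It is conjectured in \cite{KKP26} that $\Omega(n\sqrt f)$ bits are needed for any polylogarithmic stretch, which would improve its upper bound to $2/k$.

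\begin{oq}[What is the Exact Free Exponent?]
Are there deterministic $f$-EFT $(2k-1)$-distance oracles on $\Oish(n^{1+1/k}+fn)$ bits, or even on $\Oish(n^{1+1/k}+n\sqrt f)$ bits?
\end{oq}

Our results concern space. As with a spanner, answering a query involves a shortest path computation.

\begin{oq}[Can Queries be Fast?]
Can the size and stretch of Theorem~\ref{thm:main} be achieved with query time $\mathrm{poly}(f,\log(nW))$?
\end{oq}

\section{Technical Overview and Outline}

In this overview the graph is unweighted and $k$ is fixed.

\subsection{Algorithm}

The spanner algorithm of Baswana and Sen \cite{BS07} grows clusters of radius at most $k-1$ using a set $T$ of tree edges. It sorts the edges of $G$ into $O(n^{1+1/k})$ \emph{buckets}, each consisting of edges from one node to one cluster, and it keeps one edge per bucket. A fault tolerant spanner must keep spare edges as well. We instead store only the \emph{number} of edges in each bucket.

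The bucket of a node pair can be computed from the cluster labels of its two nodes, whether or not the pair is an edge. Given $F$, we subtract the failed edges from their counters; this is where we use $F\subseteq E$. We keep $O(\log n)$ independent tables of counters, and call a pair \emph{live} if its counter is positive in all of them. Every surviving edge is live. The query is answered in the graph of live pairs.

These ingredients are familiar. The liveness test is that of a counting Bloom filter \cite{FCAB00}, with clusterings in place of hash functions. Sketches of the edges from a node to a cluster appear in streaming spanner algorithms \cite{AGM12}, and failed edges are subtracted from degrees or sketches in \cite{DP20,KKP26}. Our contribution is to show that so few tables give stretch $2k-1$ under all fault sets at once.

\subsection{Analysis}

We must prove that the endpoints of a live pair are within distance $2k-1$ in $G\setminus F$. This is clear if the tree edges of some table avoid $F$. Any given edge lies in $T$ with probability $O(n^{-1/k})$, so a \emph{fixed} $F$ meets $T$ with probability $O(fn^{-1/k})$. This proves the oblivious bound. An adversary, however, can delete tree edges from every table. A union bound over all fault sets would need about $f$ tables, which costs more than storing a spanner.

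We take a union bound over node pairs instead. Fix a pair $e$, and call a set of at most $f$ edges a \emph{cut} if it destroys all short paths between the endpoints of $e$. Call an edge \emph{forced} if it lies in every cut. If the bucket of $e$ contains only forced edges, then every cut brings its counter to zero, regardless of what the cut does to $T$. This property does not mention $F$, and we show that it is likely. The reason is that the intersection of all cuts is already the intersection of at most $f+1$ of them: take one cut, and for each of its unforced edges take another cut that omits it. It is enough for $T$ to avoid these $O(f^2)$ edges, which is likely when $f^2\ll n^{1/k}$.

Two refinements give the full theorem. For larger $f$, we split the buckets using $q$ random node colors, and spread the choice of each tree edge over $q$ alternatives. For weighted graphs, we split buckets by weight class. Rounding weights directly would lose a factor of $1+\varepsilon$ in the stretch. At the last level, where there is no slack, we therefore round only the amount by which a weight exceeds the weights of the tree edges.

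\subsection{Outline}

Section~\ref{sec:alg} defines the oracle and reduces its correctness to a property that we call isolation. Section~\ref{sec:size} counts buckets, states the isolation lemma, and derives the size bounds. Section~\ref{sec:isolation} proves the isolation lemma. Section~\ref{sec:time} treats running times and oblivious faults, and Section~\ref{sec:lower} contains the lower bounds.

\section{Algorithm and Buckets}\label{sec:alg}

The construction has two positive integer parameters, a number of colors $q\le n$ and a target degree $D$. They satisfy
\begin{equation}\label{eq:params}
q\le D\qquad\text{and}\qquad D^k\ge nq^{k-1}.
\end{equation}
We put $q_0=1$, and $q_i=q$ for $i\ge1$. Ties between edges of equal weight are broken in a fixed way.

\subsection{Clustering}

Algorithm~\ref{alg:cluster} is a variant of the clustering of \cite{BS07}. For each level $i\in\{0,\dots,k-1\}$ it gives every node $v$ a \emph{threshold} $r_i(v)$. If the threshold is finite, then $v$ also receives a \emph{center} $c_i(v)\in A_i$.

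\begin{algorithm}[ht]
\DontPrintSemicolon
\textbf{Input:} Graph $G=(V,E)$, positive integers $k,q,D$\;
Let $T\gets\emptyset$ and $A_0\gets V$, and let $c_0(v)\gets v$ and $r_0(v)\gets0$ for all $v\in V$\;
\For{$i=0,\dots,k-2$}{
 Put each $c\in A_i$ into $A_{i+1}$ independently with probability $q_i/D$\;
 \ForEach{$x\in V$}{
  For $c\in A_i$, let $L_i(x,c)$ list, in order of weight, the edges $(x,y,w)\in E$ with $w\ge\max\{r_i(x),r_i(y)\}$ and $c_i(y)=c$\;
  For each $c\in A_{i+1}$, pick a position in $[q_i]$ uniformly and independently; $x$ \emph{marks} the edge at that position of $L_i(x,c)$, if there is one\;
  \eIf{$x$ marked an edge in this round}{
   Let $(x,y,w)$ be the lightest such edge, and add it to $T$\;
   Set $r_{i+1}(x)\gets w$ and $c_{i+1}(x)\gets c_i(y)$\;
  }{Set $r_{i+1}(x)\gets\infty$\;}
 }
}
\Return{$T$ and all thresholds and centers}
\caption{Clustering}\label{alg:cluster}
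\end{algorithm}

\begin{lemma}\label{lem:tree}
The output of Algorithm~\ref{alg:cluster} has the following properties.
\begin{enumerate}
\item If $r_i(v)<\infty$, then $T$ contains a walk from $v$ to $c_i(v)$ with $i$ edges, each of weight at most $r_i(v)$.
\item For every fixed $F\subseteq E$, we have $\Pr[T\cap F\ne\emptyset]\le 2k|F|/D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first item is trivial for $i=0$. If $x$ adds $(x,y,w)$ to $T$ in round $i$, then $r_{i+1}(x)=w\ge r_i(y)$. So this edge, followed by the walk from $y$ to $c_i(y)=c_{i+1}(x)$, is the required walk for $x$.

For the second item, fix an edge and a round $i$, and condition on the earlier rounds. The edge belongs to at most one list of each of its endpoints. Each endpoint therefore marks it with probability at most $(q_i/D)(1/q_i)=1/D$. Now sum over endpoints, rounds, and edges of $F$.
\end{proof}

\subsection{Buckets and Tables}

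A \emph{candidate} is a triple $e=(u,v,w)$ consisting of two distinct nodes, in no particular order, and a weight $w\in[W]$. Every edge of $G$ is a candidate. After clustering, we give each node $v$ an independent, uniformly random color $\chi(v)\in[q]$.

\begin{definition}[Types and Buckets]\label{def:bucket}
Let $e=(u,v,w)$ be a candidate.
\begin{itemize}
\item Its \emph{level} is the largest $i\le k-1$ with $w\ge\max\{r_i(u),r_i(v)\}$.
\item Its \emph{owner} $x$ is the endpoint with the larger value of $r_{i+1}$ if $i\le k-2$, and the endpoint with the larger value of $r_{k-1}$ if $i=k-1$. Ties are broken by node name. Let $y$ be the other endpoint.
\item Its \emph{class} is $j=\lfloor\log_{1+1/k}w\rfloor$ if $i\le k-2$, and $j=\lfloor\log_2(w-r_{k-1}(x)+1)\rfloor$ if $i=k-1$.
\end{itemize}
The \emph{type} of $e$ is $\tau(e)=(i,x,c_i(y),j)$, and its \emph{bucket} is $\beta(e)=(\tau(e),\chi(y))$.
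\end{definition}

Since $(1+1/k)^k\ge2$, each level has at most $\Lambda:=1+k\log_2W$ classes.

A \emph{table} stores $T$, the thresholds, the centers, and the colors. For each bucket that contains an edge of $G$, it also stores the name of the bucket and a \emph{counter} equal to the number of edges of $G$ in it. All other counters are understood to be zero. A table thus takes $O(kn)$ words plus $O(1)$ words per stored counter, and it determines $\beta(e)$ for every candidate $e$. The oracle is a collection of tables.

Any edge of the right type can stand in for a candidate, in the following sense.

\begin{definition}[Detours]
A \emph{detour} for a candidate $(u,v,w)$ is a path in $G$ from $u$ to $v$ with at most $2k-1$ edges and length at most $(2k-1)w$.
\end{definition}

\begin{lemma}\label{lem:detour}
Let $e$ be a candidate, and let $e'\in E$ satisfy $\tau(e')=\tau(e)$. Then $T\cup\{e'\}$ contains a detour for $e$. If $e$ and $e'$ have the same endpoints, then $e'$ is itself a detour for $e$.
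\end{lemma}
\begin{proof}
Let the common type be $(i,x,c,j)$, and write $e=(x,y,w)$ and $e'=(x,y',w')$. Walk from $x$ along $e'$ to $y'$, and then use Lemma~\ref{lem:tree} to walk in $T$ from $y'$ to $c$ and from $c$ to $y$. This walk has $2i+1\le2k-1$ edges, and its length is at most $w'+i\,r_i(y')+i\,r_i(y)$. We bound this length in two cases.
\begin{itemize}
\item Suppose $i\le k-2$. Then $r_i(y')\le w'$ and $r_i(y)\le w$, and equality of classes gives $w'\le(1+1/k)w$. The length is at most
\[(k-1)(1+1/k)w+(k-2)w\le(2k-1)w.\]
\item Suppose $i=k-1$, and put $\rho=r_{k-1}(x)\le w$. Since $x$ owns both $e$ and $e'$, the thresholds $r_i(y)$ and $r_i(y')$ are at most $\rho$. Equality of classes gives $w'-\rho\le2^{j+1}-2\le2(w-\rho)$. The length is at most
\[w'+2(k-1)\rho\le(2k-1)\rho+2(w-\rho)\le(2k-1)w.\]
\end{itemize}
The walk contains a path from $x$ to $y$, and this path is a detour. Since the walk uses $e'$, we have also shown that $w'\le(2k-1)w$, which proves the last claim.
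\end{proof}

\subsection{Queries and Correctness}

\begin{algorithm}[ht]
\DontPrintSemicolon
\textbf{Input:} A collection of tables and a valid query $(u,v,F)$\;
In every table, subtract $1$ from the counter of $\beta(e)$ for each $e\in F$\;
Call a candidate \emph{live} if the counter of its bucket is positive in every table\;
Let $\widehat G$ be the graph on $V$ that contains the lightest live candidate of each node pair, if there is one\;
Compute $\widehat d=(2k-1)\cdot\dist_{\widehat G}(u,v)$, and restore the counters\;
\Return{$\widehat d$}
\caption{Answering a query}\label{alg:query}
\end{algorithm}

Queries are answered by Algorithm~\ref{alg:query}. We give a sufficient condition for its correctness that does not refer to the query.

\begin{definition}[Cuts and Isolation]
A \emph{cut} for a candidate $e$ is a set of at most $f$ edges of $G$ that meets every detour for $e$. An edge of $G$ is \emph{forced} for $e$ if it belongs to every cut for $e$. In particular, all edges are forced if $e$ has no cut. A table \emph{isolates} $e$ if every edge $e'\in E$ with $\beta(e')=\beta(e)$ is forced for $e$.
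\end{definition}

\begin{theorem}[Correctness of Algorithm~\ref{alg:query}]\label{thm:correct}
If every candidate is isolated by at least one table, then Algorithm~\ref{alg:query} answers every valid query correctly with stretch $2k-1$.
\end{theorem}
\begin{proof}
Since $F\subseteq E$, after the subtraction each counter equals the number of edges of $E\setminus F$ in its bucket. Hence every edge of $G\setminus F$ is live, and $\dist_{\widehat G}\le\dist_{G\setminus F}$.

Conversely, let $e$ be a live candidate, and take a table that isolates it. The counter of $\beta(e)$ is positive, so this bucket contains an edge $e'\in E\setminus F$. This edge is forced for $e$, and so $F$ is not a cut for $e$. As $|F|\le f$, some detour for $e$ must survive in $G\setminus F$. Replacing each edge of a shortest path in $\widehat G$ by a surviving detour shows that $\dist_{G\setminus F}\le(2k-1)\dist_{\widehat G}$. The two inequalities give the theorem.
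\end{proof}

\section{Main Size Analysis (assuming isolation)}\label{sec:size}

\subsection{Bucket Counting}

\begin{lemma}[Counting Lemma]\label{lem:count}
The expected number of counters stored in a table is at most $k\Lambda nD$.
\end{lemma}
\begin{proof}
Fix a node $x$ and a level $i$. We show that the edges of level $i$ owned by $x$ occupy at most $\Lambda D$ buckets in expectation.

If $i=k-1$, then a bucket is determined by a center in $A_{k-1}$, a class, and a color. We have $\mathbb E|A_{k-1}|=nq^{k-2}/D^{k-1}$. So the expected number of buckets is at most $\Lambda nq^{k-1}/D^{k-1}$, which is at most $\Lambda D$ by \eqref{eq:params}.

Now let $i\le k-2$, and condition on the rounds before round $i$. This fixes the lists $L_i(x,c)$. Call an edge \emph{eligible} if it is among the first $q_i$ edges of one of these lists. Let $N$ be the number of eligible edges of weight less than $r_{i+1}(x)$.

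Every edge of level $i$ owned by $x$ lies in one of the lists and has weight less than $r_{i+1}(x)$, by the definitions of level and owner. The edges of $L_i(x,c)$ with weight less than $r_{i+1}(x)$ form a prefix of the list, say of length $m_c$. This prefix contributes $\min\{m_c,q_i\}$ to $N$. The endpoints other than $x$ of its edges use at most $\min\{m_c,q_i\}$ colors; for $i=0$ this holds because each list has at most one edge. The number of occupied buckets is therefore at most $\Lambda N$.

To bound $N$, sort the eligible edges by weight. If $N\ge p$, then $x$ marks none of the first $p$ of them. Suppose that $p_c$ of these $p$ edges lie in $L_i(x,c)$. The probability that $x$ marks one of those $p_c$ edges is $(q_i/D)(p_c/q_i)=p_c/D$, and these events are independent for different centers $c$. Hence
\[\Pr[N\ge p]\le\prod_c\left(1-\frac{p_c}{D}\right)\le \exp(-p/D),\]
and so $\mathbb E[N]\le\sum_{p\ge1}\exp(-p/D)\le D$.
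\end{proof}

\subsection{Isolating a Candidate}

The following lemma is proved in Section~\ref{sec:isolation}.

\begin{lemma}[Isolation Lemma]\label{lem:isolation}
For each fixed candidate $e$, the probability that a random table does not isolate $e$ is at most
\[\frac{2kf}{D}+\frac{2kf^2}{qD}.\]
\end{lemma}

\subsection{Proof Wrapup}\label{sec:wrapup}

\begin{proof}[Proof of the size bound in Theorem~\ref{thm:main}]
If $8kf>n$, then $n^{1+1/(2k-1)}f^{1-1/(2k-1)}\ge n^2/(8k)$, and we can afford to store $G$. Otherwise, let $q$ be the least positive integer with
\[n^{1/k}q^{2-1/k}\ge(8kf)^2,\qquad\text{and let}\qquad D=\left\lceil n^{1/k}q^{1-1/k}\right\rceil.\]
The inequality holds for $q=n$, so $q\le n$, and \eqref{eq:params} follows. Moreover $D^2\ge qD\ge(8kf)^2$. Both terms in Lemma~\ref{lem:isolation} are therefore at most $1/4$.

Draw $R=\lceil20\ln(nW)\rceil$ independent tables, and discard those with more than $4k\Lambda nD$ counters. By Lemma~\ref{lem:count} and Markov's inequality, a table is discarded with probability at most $1/4$. So for a fixed candidate $e$, each table is kept and isolates $e$ with probability at least $1/4$. There are fewer than $n^2W$ candidates. The hypothesis of Theorem~\ref{thm:correct} thus holds except with probability $n^2W\exp(-R/4)\le n^{-3}$.

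The tables we keep take $O(Rk\Lambda nD)$ words, which is $\Oish(nD)$ bits. If $q=1$, then $D=\lceil n^{1/k}\rceil$. If $q\ge2$, then the minimality of $q$ gives $q\le2(q-1)<2\big((8kf)^{2k}/n\big)^{1/(2k-1)}$, and hence
\[D=O\left(n^{\frac1{2k-1}}(kf)^{\frac{2k-2}{2k-1}}\right).\]
Since $k\le\log_2n$, this is the claimed bound.
\end{proof}

Theorem~\ref{thm:two} is the case $k=2$.

\begin{proof}[Proof of Theorem~\ref{thm:exactfree}]
Here $W=\Lambda=1$. Take $q=1$ and $D=\lceil n^{1/k}\rceil$, and put $\eta=1/k-2c>0$. By Lemma~\ref{lem:isolation}, a table fails to isolate a given candidate with probability at most $4kn^{-\eta}$. So $R=\lceil3/\eta\rceil=O(1)$ independent tables satisfy the hypothesis of Theorem~\ref{thm:correct} with probability $1-O(1/n)$. With probability at least $1/2$ they have at most $2RknD=O(n^{1+1/k})$ counters in total. For large $n$, some outcome has both properties. For bounded $n$ we store $G$.
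\end{proof}

\section{Proof of the Isolation Lemma}\label{sec:isolation}

Fix a candidate $e$. If it has no cut, then every table isolates it. Otherwise, fix one cut $F_0$, and let $U$ be the set of edges of $F_0$ that are not forced for $e$. For each $e'\in U$, fix a cut $F_{e'}$ that does not contain $e'$. These choices depend on $G$ and $e$, but not on the random table.

The proof rests on one observation, valid for every cut $F$ for $e$ and every $e'\in E$:
\begin{equation}\label{eq:key}
\text{if }\tau(e')=\tau(e)\text{ and }e'\notin F,\text{ then }T\cap F\ne\emptyset.
\end{equation}
Indeed, by Lemma~\ref{lem:detour} there is a detour for $e$ in $T\cup\{e'\}$, and $F$ must meet it.

Suppose that the table does not isolate $e$. Then some unforced edge $e'$ has $\beta(e')=\beta(e)$. This edge lies either outside $F_0$ or in $U$, and we bound the two possibilities separately.
\begin{itemize}
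\item If any edge outside $F_0$ shares the bucket of $e$, then \eqref{eq:key} gives $T\cap F_0\ne\emptyset$. By Lemma~\ref{lem:tree}, this has probability at most $2kf/D$.

\item Fix $e'\in U$. Applying \eqref{eq:key} to $F_{e'}$, and then Lemma~\ref{lem:tree}, we get
\[\Pr[\tau(e')=\tau(e)]\le\Pr[T\cap F_{e'}\ne\emptyset]\le 2kf/D.\]
Types depend only on the clustering. Condition on a clustering with $\tau(e')=\tau(e)$, and write $e=(x,y,w)$ and $e'=(x,y',w')$, where $x$ is the common owner. If $y=y'$, then $e'$ alone would be a detour by Lemma~\ref{lem:detour}, and so it would be forced. Hence $y\ne y'$, and $\chi(y)=\chi(y')$ has probability $1/q$. It follows that $\Pr[\beta(e')=\beta(e)]\le2kf/(qD)$.
\end{itemize}
Since $|U|\le f$, a union bound proves Lemma~\ref{lem:isolation}. \qed

\section{Running Times and the Oblivious Version}\label{sec:time}

\subsection{Construction and Query Time}

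We now complete the proof of Theorem~\ref{thm:main}. Each round of Algorithm~\ref{alg:cluster} needs to handle only the nonempty lists, whose total length is at most $2m$. The counters are obtained by sorting the edges by bucket. So all $R$ tables are built in time $\Oish(m+n)$. We keep the counters sorted, so that each can be found in time $\Oish(1)$.

For a query, fix a node pair and a table, and let $w$ increase from $1$ to $W$. The level of the candidate never decreases. Within one level its owner, center, and color are constant, and its class never decreases. So $[W]$ splits into at most $k\Lambda$ intervals on which the bucket is constant, and these intervals can be computed from the thresholds of the two nodes. The least live weight, if there is one, is the left endpoint of such an interval in some table. Each edge of $\widehat G$ can therefore be found in time $\Oish(1)$, and Dijkstra's algorithm answers the query in time $\Oish(n^2)$.

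\subsection{Certifying the Oracle}\label{sec:certify}

When $W\le\mathrm{poly}(n)$, the construction can be made error-free, with expected polynomial running time and an extra factor of $O(k)$ in size. Following the idea of Dinitz and Robelle \cite{DR20}, we replace the search for a cut by a greedy packing of paths.

To test an edge $e'$ against a candidate $e$, try $f+1$ times to find a detour for $e$ that shares no edge other than $e'$ with the detours already found. Repeats are allowed. Each search is $2k-1$ rounds of the Bellman--Ford algorithm. If all searches succeed, then no set of $f$ edges that omits $e'$ can meet all these detours, so $e'$ is forced. If a search fails, then the edges other than $e'$ used so far meet every detour, and there are at most $f':=(2k-1)f$ of them. In that case $e'$ is not forced with respect to $f'$ faults.

Now build the oracle with $f'$ in place of $f$. Accept it if every candidate has a table in which all edges of its bucket pass the test. An accepted oracle satisfies the hypothesis of Theorem~\ref{thm:correct} for $f$ faults. An oracle that satisfies this hypothesis for $f'$ faults is accepted, and this happens with high probability. We repeat until the oracle is accepted.

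\subsection{Oblivious Faults}

If $F$ avoids the tree edges of some table, then that table alone yields a sparse emulator of $G\setminus F$, together with its weights.

\begin{proof}[Proof of Theorem~\ref{thm:oblivious}]
Take $q=1$ and $D=\max\{\lceil n^{1/k}\rceil,4kf\}$, and draw and discard tables as in Section~\ref{sec:wrapup}. The size is $\Oish(nD)=\Oish(n^{1+1/k}+fn)$. Fix a valid $F$. By Lemmas~\ref{lem:tree} and~\ref{lem:count}, each table is kept and has $T\cap F=\emptyset$ with probability at least $1/4$. So with high probability the query algorithm finds such a table.

Subtract $F$ from the counters of this table. Let $H$ consist of $T$ and, for each bucket of type $(i,x,c,j)$ with a positive counter, an edge between $x$ and $c$ of weight
\[\lambda=\begin{cases}(i+1)(1+1/k)^{j+1}&\text{if }i\le k-2,\\ k\rho+2^{j+1}-2&\text{if }i=k-1,\text{ where }\rho=r_{k-1}(x).\end{cases}\]
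Let $(x,y,w)\in E\setminus F$ be any edge in this bucket, and consider the walk in $T$ from $y$ to $c$.
\begin{itemize}
\item If $i\le k-2$, the walk has length at most $iw$, and $w\le(1+1/k)^{j+1}\le(1+1/k)w$. Hence $\dist_{G\setminus F}(x,c)\le(i+1)w\le\lambda$, and $\dist_H(x,y)\le\lambda+iw\le(2k-1)w$.
\item If $i=k-1$, the walk has length at most $(k-1)\rho$, and $w-\rho\le2^{j+1}-2\le2(w-\rho)$. Hence $\dist_{G\setminus F}(x,c)\le w+(k-1)\rho\le\lambda$, and $\dist_H(x,y)\le\lambda+(k-1)\rho\le(2k-1)w$.
\end{itemize}
Thus no edge of $H$ is shorter than the corresponding distance in $G\setminus F$, and every edge of $G\setminus F$ has stretch at most $2k-1$ in $H$. So $\dist_H(u,v)$ is a correct answer, and it is computed in time $\Oish(nD)$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We prove Theorem~\ref{thm:lower} by turning an oracle into a submodular function, in the spirit of entropy bounds for index coding \cite{BKL11}.

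Let $K$ be the set of all pairs of an $s$-element node set. We view its subsets as unweighted graphs. A \emph{polymatroid} on $K$ is a monotone submodular function $h:2^K\to\mathbb R$ with $h(\emptyset)=0$. We write $h(Y\mid Z)=h(Y\cup Z)-h(Z)$. This quantity is monotone and subadditive in $Y$, and nonincreasing in $Z$. If $Y$ is partitioned into $Y_1,\dots,Y_p$, then adding the parts one at a time shows that
\begin{equation}\label{eq:marginals}
\sum_{i=1}^p h\big(Y_i\mid Z\cup(Y\setminus Y_i)\big)\le h(Y\mid Z).
\end{equation}
We call $h$ \emph{symmetric} if it is invariant under permutations of the nodes.

\subsection{From Oracles to Polymatroids}

\begin{lemma}\label{lem:polymatroid}
Let $2\le s\le n$ and $s^2\le f$. Suppose that unweighted $n$-node graphs have oblivious $f$-EFT $(2k-1)$-distance oracles on $S$ bits. Then there is a symmetric polymatroid $h$ on $K$ such that $h(K)\le2sS/n$ and
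\begin{equation}\label{eq:far}
h(\{uv\}\mid Z)\ge\gamma:=0.08\qquad\text{whenever }\dist_Z(u,v)>2k-1.
\end{equation}
\end{lemma}
\begin{proof}
Form $\lfloor n/s\rfloor\ge n/(2s)$ disjoint blocks of $s$ nodes. Let $G$ contain each pair inside a block independently with probability $1/2$, and no other edges. Let $M$ be the oracle built for $G$. We let the query algorithm see all random coins, which are independent of $G$, and we condition all entropies and mutual informations on these coins.

The blocks are independent, so their mutual informations with $M$ sum to at most $S$. Choose a block for which this quantity is at most $2sS/n$, and identify its pairs with $K$. For $Z\subseteq K$, let $X_Z$ record which pairs of $Z$ are edges, and define
\[h_0(Z)=I(M;X_K)-I(M;X_{K\setminus Z}).\]
Then $h_0(\emptyset)=0$ and $h_0(K)\le2sS/n$. For $e\notin Z$, the chain rule gives
\[h_0(\{e\}\mid Z)=1-\mathrm H\big(X_e\mid M,X_{K\setminus(Z\cup\{e\})}\big).\]
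This is nonnegative and does not increase when $Z$ grows, so $h_0$ is a polymatroid.

Suppose that $e=uv$ and $\dist_Z(u,v)>2k-1$. Let $F$ consist of the edges of $G$ in $K\setminus(Z\cup\{e\})$. This is a valid fault set, and it is determined by $X_{K\setminus(Z\cup\{e\})}$. The distance from $u$ to $v$ in $G\setminus F$ is $1$ if $e$ is an edge, and exceeds $2k-1$ otherwise. So the query $(u,v,F)$ recovers $X_e$ with probability at least $2/3$. By Fano's inequality, the conditional entropy above is at most the binary entropy of $1/3$, which is less than $0.92$. Thus $h_0$ satisfies \eqref{eq:far}.

Finally, let $h$ be the average of $h_0$ over all permutations of the block. It is symmetric and inherits the other properties.
\end{proof}

\subsection{Doubling the Distance}

\begin{lemma}\label{lem:doubling}
Let $h$ be a symmetric polymatroid on $K$ that satisfies \eqref{eq:far}. Let $\ell=\lceil\log_2(2k)\rceil$, and let $a\ge2$ be an integer with $4a^\ell\le s$. Then $h(K)\ge\gamma sa/2^{\ell+2}$.
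\end{lemma}
\begin{proof}
For a node $u$ and a node set $P$, write $uP$ for the star $\{uv:v\in P\}$. Put $\mu=8h(K)/s$. We first find a star with $a$ leaves whose marginal value is at most $\mu$. We then repeatedly double the distance between its leaves, at the cost of doubling this value.

\paragraph{A cheap star.}
Take $\lfloor s/(4a)\rfloor\ge s/(8a)$ node-disjoint copies of the complete bipartite graph $K_{a,a}$. They use at most $s/2$ nodes, and their edges split into at least $s/8$ stars, one for each left node. By \eqref{eq:marginals}, one of these stars has marginal value at most $\mu$ given all the others. Let $u$ be its center. Let $B$ be the union of the copies that do not contain $u$, and let $V'$ be the set of nodes outside these copies, so that $|V'|\ge s/2\ge2a^\ell$.

For graphs $Z$ on $V'$, define $g(Z)=h(Z\mid B)$. Since $B$ has no node in $V'$, the function $g$ is a symmetric polymatroid on the pairs of $V'$, and it satisfies \eqref{eq:far}.

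A \emph{gadget of order $j$} is a graph $J$ on at most $2a^j-1$ nodes of $V'\setminus\{u\}$, with a set $P$ of $a$ of its nodes called terminals, such that
\begin{itemize}
\item any two terminals are at distance at least $2^j$ in $J$, and
\item $g(uP\mid J)\le2^{j-1}\mu$.
\end{itemize}
Deleting $u$ from its copy of $K_{a,a}$ gives a gadget of order $1$, whose terminals are the right nodes.

\paragraph{Doubling.}
Let $(J,P)$ be a gadget of order $j<\ell$. By \eqref{eq:marginals} there is a terminal $v$ such that, with $Q=P\setminus\{v\}$,
\[g(\{uv\}\mid J\cup uQ)\le2^{j-1}\mu/a.\]
Place $a$ copies $J_1,\dots,J_a$ of $J$ in $V'\setminus\{u\}$, so that each node of $Q$ is its own image in every copy and the copies are otherwise disjoint. They need at most $a(2a^j-1)\le2a^{j+1}-1$ nodes, so there is room. Let $v_i$ be the image of $v$ in $J_i$. Put $J'=\bigcup_iJ_i$ and $P'=\{v_1,\dots,v_a\}$.

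A path in $J'$ between two nodes of $P'$ must visit $Q$. Its part up to the first visit lies in one copy and joins two terminals of that copy, and so does its part from the last visit onward. Hence its length is at least $2^{j+1}$. Moreover,
\begin{align*}
g(uP'\mid J')&\le g(uQ\mid J')+\sum_{i=1}^a g(\{uv_i\}\mid J'\cup uQ)\\
&\le g(uQ\mid J_1)+\sum_{i=1}^a g(\{uv_i\}\mid J_i\cup uQ)\\
&= g(uQ\mid J)+a\cdot g(\{uv\}\mid J\cup uQ)\;\le\;2^j\mu.
\end{align*}
The equality holds because each $J_i$ is the image of $J$ under a permutation of $V'$ that fixes $u$ and every node of $Q$. So $(J',P')$ is a gadget of order $j+1$.

\paragraph{Conclusion.}
Let $(J,P)$ be a gadget of order $\ell$. For each $v\in P$, the distance from $u$ to $v$ in $J\cup u(P\setminus\{v\})$ is at least $1+2^\ell>2k-1$. By \eqref{eq:far} and \eqref{eq:marginals},
\[\gamma a\le g(uP\mid J)\le2^{\ell-1}\mu=2^{\ell+2}h(K)/s.\qedhere\]
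\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $s=\lfloor\sqrt f\rfloor$ and $a=\lfloor(s/4)^{1/\ell}\rfloor$. Since $2^\ell<4k$, we have $n\ge s\ge16k\ge2^{\ell+2}$. Hence $a\ge2$ and $a=\Omega(f^{1/(2\ell)})$. Lemmas~\ref{lem:polymatroid} and~\ref{lem:doubling} give $2sS/n\ge\gamma sa/2^{\ell+2}$, and so $S=\Omega(na/k)=\Omega(nf^{1/(2\ell)}/k)$.
\end{proof}

\subsection{The Range of Free Fault Tolerance}

For deterministic oracles we use the following result.

\begin{theorem}[Parter and Tzalik \cite{PT26}]\label{thm:pt}
Let $1\le f\le\binom n2$. A deterministic oracle that decides whether $G\setminus F$ is connected, for every simple $n$-node graph $G$ and every $F\subseteq E(G)$ with $|F|\le f$, needs $\Omegaish(f^{1/4}n)$ bits in the worst case.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
The lower ends of the two intervals are given by Theorems~\ref{thm:main} and~\ref{thm:oblivious}. For the upper ends, suppose that $\Oish(n^{1+1/k})$ bits suffice for $n^c$ faults, where $0<c\le2$. A deterministic distance oracle decides connectivity, since its answer is finite exactly when the two nodes are connected. Theorem~\ref{thm:pt} therefore gives $c/4\le1/k$. For an oblivious oracle, Theorem~\ref{thm:lower} gives $c/(2\ell)\le1/k$.
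\end{proof}

\end{document}
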